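# Mixing time and spectral gap of the lifted TASEP from the left steps of its pointer

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lifted TASEP is a nonreversible Markov chain that samples $N$ hard particles on a ring of $L$ sites. At the critical pullback it has been conjectured to mix in order $L^2$ steps, to have a spectral gap of order $L^{-2}$, and to decorrelate density fluctuations in order $L^{3/2}$ steps. We prove the first and third statements. There is cutoff at time $NL/2$ when the limiting density is irrational, and an explicit profile without cutoff at fixed rational density. We also determine the order of the gap at every density. It is $L^{-2}$ at rational densities, but $L^{-7/4+o(1)}$ at almost every density. The proofs read the left steps of the pointer as a Markov chain indexed by the particles.

## 1. Introduction

A lifted Markov chain enlarges the state space of a sampler in order to replace diffusive motion by persistent motion. The principle was analysed by Chen, Lovász and Pak (1999) and by Diaconis, Holmes and Neal (2000). For particle systems it underlies the event-chain Monte Carlo method of Bernard, Krauth and Wilson (2009). Large speed-ups are observed in practice, but few have been proved for interacting particles.

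Essler and Krauth (2024) proposed the lifted TASEP with pullback as a lattice model of this method. From simulations and the Bethe ansatz, mostly at half filling, they predicted three time scales at the critical pullback: $L^2$ for the mixing time, $L^2$ for the inverse spectral gap, and $L^{3/2}$ for the autocorrelation of the structure factor. The mismatch between the last two was examined by Essler, Gipouloux and Krauth (2025). Maggs (2024) connected event chains with true self-repelling motion. Massoulié, Erignoux, Toninelli and Krauth (2025) related the lifted TASEP to true self-avoiding walks and formulated a conjecture for its mixing time.

To our knowledge none of the three predictions has been proved, and the closest theorems concern other dynamics. Counted in single-particle updates, symmetric exclusion on the ring mixes in order $L^3\log L$ steps (Lacoin, 2016) and the TASEP in order $L^{5/2}$ steps (Schmid and Sly, 2022). Lei and Krauth (2018) obtained bounds $O(N^2\log N)$ and $O(N^2)$ for hard-sphere event chains that are restarted according to particular schedules. For the event chain of $n$ harmonic oscillators, Eberle and Lörler (2025) bounded the relaxation time below by order $n^{3/2}$, and above by order $n^2$ after modifying the dynamics.

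Here we settle the three questions for the unmodified critical chain. Our argument has parallels with the approach of Andreoletti, Loukianova and Matias (2015) to inference for a walk in a Markov environment. They stop the walk at a hitting time and record its left steps site by site, as did Kesten, Kozlov and Spitzer (1975). Given the environment, this record is a Markov chain in space, and a small set and a drift condition then yield Harris recurrence. Our walk is the pointer and its environment is the initial configuration. The record of left steps gives both a small set and a return estimate at the scale $L^{3/2}$, uniformly in $L$. One variable relaxes more slowly, and we identify it explicitly.

Several ideas are borrowed. The description of a self-repelling walk by coalescing curves is due to Tóth (1995) and Tóth and Werner (1998); see Kosygina and Peterson (2025) for the functional limit theorem on the line. We use the splitting construction of Athreya and Ney (1978) and Nummelin (1978). A spectral gap governed by Diophantine approximation was found for a card shuffle by Angel, Peres and Wilson (2008). We do not treat noncritical pullback, where the predicted scale is $L^{5/2}$.

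Section 2 introduces the model and its left steps. Section 3 contains the results, Section 4 gives examples, and Section 5 contains the proofs.

## 2. Model description

### 2.1. The lifted TASEP

Fix integers $3\le N<L$ and a *pullback* $\alpha\in(0,1)$. Put $M=L-N$ and $m=M/N$. A state consists of $N$ occupied sites of $\mathbb Z/L\mathbb Z$ and a pointer to one particle, called active. A step has two parts.

1. The active particle advances by one site if that site is empty. Otherwise the pointer passes to the blocking particle.
2. With probability $\alpha$, the pointer then passes to the preceding particle.

The first part and the pullback are both bijections of the state space, so the uniform law $\pi$ is stationary. Let $P$ be the transition matrix.

We unroll the ring. A *labelled state* consists of increasing positions $(x_i)_{i\in\mathbb Z}$ with $x_{i+N}=x_i+L$, and the index $I\in\mathbb Z$ of the active particle. Define heights and centred heights by
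$$y_i=x_i-i,\qquad z_i=y_i-mi .$$
Then $y$ is a *profile*, meaning a nondecreasing integer sequence with $y_{i+N}=y_i+M$, and $z$ is $N$-periodic. Each step uses one Bernoulli$(\alpha)$ coin.

- If $y_I<y_{I+1}$, then $y_I$ and its periodic copies increase by one. We call this a *move*. If the coin is 1, then $I$ also decreases by one, which is a *left step*.
- If $y_I=y_{I+1}$ and the coin is 0, then $I$ increases by one, which is a *right step*. If the coin is 1, nothing changes.

Let $X=x_I$, and let $g=(y_{I+i+1}-y_{I+i})_{0\le i<N}$ be the gaps seen from the pointer. The labelled state is equivalent to $(g,I,X)$, and the original state to $(g,X\bmod L)$. Under $\pi$, the vector $g$ is uniform on its $\binom{L-1}{N-1}$ values.

### 2.2. Problem and motivation

We want to determine
$$d(t)=\max_\eta\|P^{\lfloor t\rfloor}(\eta,\cdot)-\pi\|_{\rm TV},\qquad t_{\rm mix}=\min\{t:d(t)\le 1/4\},$$
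$$\operatorname{gap}=1-\max\{|\lambda|:\lambda\neq1\text{ is an eigenvalue of }P\},$$
and the correlation time of the structure factor
$$S=\frac1N\Big|\sum_{i=1}^N e(x_i/L)\Big|^2,\qquad e(x):=\exp(2\pi\mathrm i x).$$

Comparison with a reversible chain loses the speed-up. Indeed, testing against the first Fourier mode shows that $(P+P^*)/2$ has gap $O(L^{-3})$. Following the pointer in time is also difficult, because it rewrites its environment as it moves. We therefore describe its trajectory one particle at a time.

### 2.3. The underlying chain of left steps

A *cell* is a pair $(i,h)\in\mathbb Z^2$, identified with $(i+N,h+M)$. Its centred height is $h-mi$. Mark all cells independently with probability $\alpha$. When particle $i$ moves to height $h$, use the mark of $(i,h)$ as the coin. Use independent coins when the particle is blocked. No cell is entered twice, so this constructs the chain.

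The marks determine the sequence of moves and right steps. Each right step takes an independent geometric time of mean $1/(1-\alpha)$.

The *forward curve* from $(i,h)$ starts with $h_i=h$, and $h_{k+1}$ is the lowest marked height in column $k+1$ that is at least $h_k$. For the *backward curve*, $h_{k-1}$ is the highest marked height in column $k$ that is at most $h_k$. Curves of the same kind do not cross. Over at most $N$ steps, a curve is a *geometric walk*: its increments $h_{k+1}-h_k$ are independent with law $\alpha(1-\alpha)^n$, $n\ge0$.

**Lemma 2.1.** *Consider any time, and let $r<N$ and $h\le y_I$. If the last exits from particles $I+1,\dots,I+r$ were left steps, then on $[I,I+r]$ the profile is at or above the forward curve from $(I,h)$. If the last exits from $I-r,\dots,I-1$ were right steps, the same holds on $[I-r,I]$ for the backward curve.*

*Proof.* If the last exit from $k+1$ was a left step, then $(k+1,y_{k+1})$ is marked and $y_{k+1}\ge y_k$. If the last exit from $k-1$ was a right step, particles $k-1$ and $k$ had equal heights at that time, and $k$ has met no mark since. Hence column $k$ has no mark in $(y_{k-1},y_k]$. Both claims follow by induction. ∎

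Let $T_{j,h}$ be the first time at which $I=j$ and $y_j=h$.

**Lemma 2.2.** *Start from a profile $y$ with $I=0$. Let $a\le0\le j\le b$ with $1\le b-a\le N-2$. Let $y'$ be a profile that equals $y$ outside $[a,b]+N\mathbb Z$ and satisfies*
$$y'_i>y_{i+1}\qquad(a\le i<b).$$
*Suppose that:*

- *for $j\le i<b$, the only mark of column $i+1$ in $[y'_i,y'_{i+1}]$ is $y'_{i+1}$;*
- *for $a\le i<j$, the only mark of column $i+1$ in $[y'_i,y'_{i+1}]$ is $y'_i$;*
- *column $a$ has no mark in $(y_a,y'_a]$.*

*Then $T=T_{j,y'_j}$ is almost surely finite and the profile at time $T$ is $y'$. These conditions prescribe $b-a$ marked and $y'_b-y_a$ unmarked cells, all between $y$ and $y'$. Their probability is*
$$\alpha^{b-a}(1-\alpha)^{y'_b-y_a}.\tag{1}$$

*Proof.* We check by induction on $t\le T$ that $a\le I_t\le b$, that $y(t)\le y'$, and that

- (a) $y_i(t)\le y'_{i-1}$ whenever $I_t<i\le j$;
- (b) $y_i(t)<y'_i$ whenever $j\le i\le I_t$ and $t<T$.

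All of this holds at time 0. A left step from $i\in(a,j]$ occurs at a mark of height at most $y'_i$, hence at most $y'_{i-1}$. This preserves (a), which prevents particles to the left of $j$ from exceeding $y'$. There is no left step from $a$.

A right step from $i\ge j$ requires $y_{i+1}(t)=y_i(t)<y'_i\le y'_{i+1}$. It therefore preserves (b), and is impossible for $i=b$. A particle $i>j$ that reaches $y'_i$ meets a mark, and the pointer leaves it. For $i=j=I_t$, (b) follows from the definition of $T$. Finally, (b) prevents the particles $i\geq j$ from exceeding $y'$. This completes the induction. Only finitely many moves are available, so $T<\infty$.

Now work outwards from $y_j(T)=y'_j$. Let $j\le i<b$ and $y_i(T)=y'_i$. Then particle $i+1$ has moved, and it rests on a mark in $[y'_i,y'_{i+1}]$, which must be $y'_{i+1}$. Let $a\le i<j$ and $y_{i+1}(T)=y'_{i+1}$. Then particle $i+1$ has entered the marked cell at height $y'_i$, and the pointer could return to it only after particle $i$ reached that height. Counting the prescribed cells gives (1). ∎

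Thus the heights of the last left steps, read outwards from $j$, follow geometric walks until they meet the environment $y$.

## 3. Assumptions and results

### 3.1. Construction of the slow variable

Put $A(g)=\sum_{i=1}^N(z_i-z_I)$, so that $|A|\le NM$, and define
$$H=\sum_{i=1}^Nz_i+I=NX-(L-1)I+A(g).\tag{2}$$
At every step, blocked or not, $H$ increases by one minus the coin. Hence
$$(H_t-H_0)_{t\ge0}\ \text{ is a random walk with Bernoulli}(1-\alpha)\text{ steps.}\tag{3}$$
In particular, for $k\in\mathbb Z$, the function $e(kH/(L-1))$ is an eigenfunction of the labelled chain with eigenvalue
$$\lambda_k=\alpha+(1-\alpha)\,e\big(k/(L-1)\big).$$

The different labellings of one state are obtained by replacing $(I,X)$ with $(I+i,X+nL)$, for $i,n\in\mathbb Z$. This changes $H$ by
$$nNL-i(L-1).\tag{4}$$
The eigenfunction thus descends to the original chain when $kN/(L-1)$ is an integer. We will show that it gives a slow mode when this number is close to an integer, and that all modes slower than $L^{3/2}$ arise in this way.

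### 3.2. Assumptions and results

The parameters $N$ and $\alpha$ depend on $L$. Fix $\rho_0>0$ and $\kappa\geq0$.

**Assumption 1** (Density). $\rho_0\le N/L\le1-\rho_0$.

**Assumption 2** (Critical pullback). $|\alpha-N/L|\le\kappa L^{-1/2}$.

The second assumption includes the critical value $\alpha=N/L$ of Essler and Krauth. It says that the centred height of a geometric walk has drift $O(L^{-1/2})$ per step.

Both assumptions are in force from now on, and $L$ is large. The constants $c,C>0$, and those implicit in $\asymp$, depend only on $\rho_0$ and $\kappa$.

Let $\Phi(v)$ be the total variation distance between a Gaussian of variance $v$ reduced modulo 1 and the uniform law:
$$\Phi(v)=\int_0^1\Big|\sum_{n\ge1}\exp(-2\pi^2n^2v)\cos(2\pi nx)\Big|\,dx .$$

**Theorem 3.1** (Mixing). *We have $t_{\rm mix}\asymp L^2$. If $N/L\to\rho$, then:*

1. *for $s<\rho/2$, $d(sL^2)\to1$;*
2. *for $s>\rho/2$ and $\rho$ irrational, $d(sL^2)\to0$;*
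3. *for $s>\rho/2$ and $N/L=p/q$ fixed and in lowest terms, $d(sL^2)\to\Phi\big(p(q-p)s\big)$.*

*For the densities in parts 2 and 3, $t_{\rm mix}\sim NL/2$.*

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and set
$$\gamma_*=\min_{k\ge1}\Big\{\frac{k^2}{L^2}+\frac{\|kN/L\|^2}{L^{3/2}}\Big\}.$$
Dirichlet's approximation theorem, applied with $k\le L^{1/8}$, gives $L^{-2}\le\gamma_*\le CL^{-7/4}$.

**Theorem 3.2** (Spectral gap). *We have $\operatorname{gap}\asymp\gamma_*$. If $N/L=p/q$ is fixed and in lowest terms, then*
$$\operatorname{gap}\sim 2\pi^2p(q-p)\,L^{-2}.$$

**Theorem 3.3** (Structure factor). *For the stationary chain, the correlation between $S_0$ and $S_t$ tends to $1$ if $t/L^{3/2}\to0$, and to $0$ if $t/L^{3/2}\to\infty$.*

## 4. Illustration: examples

**Example 1** (Half filling). Let $L=2N$ and $\alpha=1/2$. Then
$$t_{\rm mix}\sim N^2,\qquad \operatorname{gap}\sim\frac{\pi^2}{2N^2}.$$
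At time $N^2$ the distance to equilibrium drops from 1 to $\Phi(1/4)\approx0.0046$. The remainder decays on the scale $N^2$, so there is no cutoff. The structure factor does not detect this slow mode, which accounts for the mismatch between the two predicted relaxation scales.

**Example 2** (Irrational density). Let $N=\lfloor\rho L\rfloor$. If $\rho$ is badly approximable, for instance $(\sqrt5-1)/2$, then $k\|k\rho\|$ is bounded below and the gap has order $L^{-7/4}$. For almost every $\rho$, the quantity $k^{1+\epsilon}\|k\rho\|$ is bounded below for each $\epsilon>0$, so the gap is $L^{-7/4+o(1)}$. In both cases there is cutoff at $NL/2$.

**Example 3** (Near half filling). Let $N=\lfloor L/2+L^{1-\beta}\rfloor$ with $1/8<\beta<1/4$. The minimum defining $\gamma_*$ is attained at $k=2$, and the gap has order $L^{-3/2-2\beta}$. Every exponent between $7/4$ and $2$ therefore occurs.

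## 5. Proofs

Put $\ell=L^{3/2}$. Let $V_t$ be the number of moves up to time $t$. By (2),
$$V_t=(H_t-H_0)-(I_t-I_0),\qquad |X_t-X_0|\le C\big(|I_t-I_0|+L+t/L\big).\tag{5}$$
Define the *deficit*
$$D(g)=\sum_{i=1}^N(\max z-z_i).$$
Since $z_{i+1}\ge z_i-m$, we have $D\le(N-1)M/2$, with equality when all particles are adjacent. Under $\pi$, the maximal inequality for sampling without replacement gives $\max z-\min z=O_P(\sqrt L)$, and so $D=O_P(\ell)$.

### 5.1. Properties of the underlying chain

We first bound the winding of the pointer.

**Lemma 5.1.** *For every initial state and every $t$,*
$$\mathbb E\exp\Big(\frac cL\max_{s\le t}|I_s-I_0|\Big)\le C^{1+t/\ell}.$$

*Proof.* Choose $i\in[I_0+N,I_0+2N)$ at which $z(0)$ is maximal. When the pointer first reaches $i$, the last exits from $i-N+1,\dots,i-1$ were right steps. By Lemma 2.1, the profile then dominates the backward curve from $(i,y_i(0))$ over a whole period.

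By Donsker's theorem, with probability at least $c$ the sum of the centred heights of this curve exceeds $N\max z(0)+\ell$. On that event, reaching $i$ requires more than $\ell$ moves. The strong Markov property now bounds the probability of reaching $I_0+2rN$ within $\ell$ steps by $(1-c)^r$.

Forward curves give the same bound for $I_0-2rN$. This proves the claim for $t\le\ell$, and the Markov property extends it to all $t$. ∎

For a constant $K\geq 1$, set
$$\mathcal G=\{g:\max z-\min z\le K\sqrt N\},\qquad \sigma=\min\{t\ge1:g_t\in\mathcal G\}.$$

**Lemma 5.2.** *One can fix $K$ so that $\pi(\mathcal G)\ge1/2$ and the following holds. For each $\epsilon\in(0,1)$, all large $L$, and all $g$ and $t$,*
$$\mathbb P_g(\sigma>t)\le C\exp\Big(-\frac{c_\epsilon t}{L}\Big)+C\exp\Big(-c\,\frac{(1-\epsilon)(1-\alpha)t-D(g)}{\ell}\Big).\tag{6}$$

*Proof.* For a level $u$, consider all forward and backward curves of length at most $N$ that start at a centred height in $[u,u+1)$. Let $E(u)$ be the event that they all stay within $K\sqrt N/2$ of $u$.

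We claim that $\mathbb P(E(u))\ge1/2$ for large $K$. Cut the ring into four arcs of nearly equal length. Across each arc, in both directions, run curves from the centred heights $u\pm kr\sqrt N$, $1\le k\le5$, rounded to cells. For large $r$, Kolmogorov's inequality shows that with probability at least $1/2$ none of these curves deviates by more than $r\sqrt N/3$. A curve in the definition of $E(u)$ runs through at most five successive arcs. In the $k$th arc it is trapped between the two curves of index $k$. Thus $K\geq12r$ suffices.

Put $u_n=\max z(0)+2nK\sqrt N$ for $n\ge1$. The events $E(u_n)$ depend on disjoint bands of cells, so they are independent. Suppose that $E(u_n)$ holds, and stop when the active particle first has centred height at least $u_n$. At that time all centred heights are less than $u_n+1$.

Following last exits from a visited particle leads to the active one, and the path never turns back. So Lemma 2.1 shows that every visited particle has centred height at least $u_n-K\sqrt N/2$. The right neighbour of such a particle then has centred height above $\max z(0)$, and must itself have moved. Hence all particles have been visited and $g\in\mathcal G$. Counting moves, we obtain
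$$\mathbb P_g\big(V_\sigma>D(g)+3nKN^{3/2}\big)\le2^{-n}.$$

Finally, (3), (5) and Lemma 5.1 give
$$\mathbb P\big(V_t<(1-\epsilon)(1-\alpha)t\big)\le C\exp(-c_\epsilon t/L).$$
The last two bounds imply (6). ∎

Next we show that $\mathcal G$ is a small set, keeping track of position and time. Let
$$\mathcal R=\big\{(j,h)\in\mathbb Z^2:\ 0\le j\le N/4,\ \ 8K\sqrt N\le h-\lfloor mj\rfloor\le9K\sqrt N\big\},$$
$$\bar A(g)=\Big\lfloor\frac{A(g)}{1-\alpha}\Big\rfloor,\qquad B(j,h)=\Big\lfloor\frac{Nh-(M-1)j}{1-\alpha}\Big\rfloor .$$

**Proposition 5.3.** *Start from $I=y_0=0$ and $g\in\mathcal G$. For $(j,h)\in\mathcal R$, $g'\in\mathcal G$ and any integer $|\zeta|\le L^{3/4}$,*
$$\mathbb P\big(T_{j,h}=\bar A(g')-\bar A(g)+B(j,h)+\zeta,\ \ g_{T_{j,h}}=g'\big)\ge cL^{-3/4}\pi(g').\tag{7}$$

*Proof.* Let $Y$ be the profile with $Y_j=h$ and gaps $g'$ seen from $j$. In units of $K\sqrt N$, the centred heights of $y$ lie in $[-1,1]$ and those of $Y$ in $[6,10]$. Lemma 2.2 cannot change the whole ring at once, so we apply it twice and sum over intermediate profiles.

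*The intermediate profiles.* Put $n=\lfloor N/8\rfloor$ and consider the corridor
$$\mathcal C=\{(i,u):y_{i+1}<u<Y_{i-1}\}.$$

Let $U$ be a two-sided geometric walk with $U_0=\lfloor3K\sqrt N\rfloor$. Call it favourable if its first point outside $\mathcal C$ on the left is above $\mathcal C$, at an index $a_2\ge-n$, and its first point outside $\mathcal C$ on the right is below $\mathcal C$, at an index $b_1\le n$.

Let $U'$ be a two-sided geometric walk through a cell $(-4n,h_0)$ whose centred height is in $[3K\sqrt N,4K\sqrt N]$. Let $[a_1,r]$ be the maximal interval around $-4n$ on which it stays in $\mathcal C$. Call it favourable if $[a_1,r]\subset[-5n,-3n]$ and it exits below $\mathcal C$ on the left and above $\mathcal C$ on the right.

By Donsker's theorem, each walk is favourable with probability at least $c$, uniformly in $y$, $Y$ and $h_0$. From two favourable pieces define
$$W=\begin{cases}U'&\text{on }[a_1,r],\\ Y&\text{on }(r,a_2),\\ U&\text{on }[a_2,b_1],\\ y&\text{on }(b_1,a_1+N).\end{cases}$$
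This extends to a profile, which determines $h_0$ and both pieces.

*Their total probability.* By the definition of $\mathcal C$, Lemma 2.2 applies to the passage from $(y,0)$ to $(W,0)$ on $[a_1,b_1]$. It also applies to the passage from $(W,0)$ to $(Y,j)$ on $[a_2,r+N]$. The two sets of prescribed cells are disjoint. Let $E_W$ be the event that both prescriptions hold. These events are disjoint for different $W$, since $W$ is the profile at time $T_{0,U_0}$. By (1) and $Y_{r+N}=Y_r+M$,
$$\mathbb P(E_W)=\alpha^N(1-\alpha)^M\cdot\Big[\alpha^{b_1-a_2}(1-\alpha)^{W_{b_1}-W_{a_2}}\Big]\cdot\Big[\alpha^{r-a_1}(1-\alpha)^{Y_r-y_{a_1}}\Big].$$

The first bracket is the probability of the given piece of $U$. The second is the probability of the given piece of $U'$ together with its two exits, which contribute the factors $(1-\alpha)^{W_{a_1}-y_{a_1}}$ and $(1-\alpha)^{Y_r-W_r}$. There are order $\sqrt N$ choices of $h_0$. Summing and using Stirling's formula with Assumption 2, we get
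$$\sum_W\mathbb P(E_W)\ge c\sqrt N\,\alpha^N(1-\alpha)^M\ge c\,\pi(g').$$

*The elapsed time.* Let $v\asymp\ell$ be the number of cells between $y$ and $Y$, and let $Z$ be the number of marks among them. Condition on $E_W$. Among the prescribed cells, the number of unmarked ones is $m$ times the number of marked ones, up to $O(\sqrt L)$. The other cells remain independent. Since $\alpha(1+m)=1+O(L^{-1/2})$, we have $|Z-\alpha v|\le CL^{3/4}$ with conditional probability at least $1/2$.

There are $Z$ left steps and $Z+j$ right steps. Given the marks, $T_{j,h}-v$ is therefore a sum of $Z+j$ independent geometric variables of mean $1/(1-\alpha)$. On the preceding event, the conditional mean of $T_{j,h}$ is
$$\frac{v+j}{1-\alpha}+O(L^{3/4})=\bar A(g')-\bar A(g)+B(j,h)+O(L^{3/4}),$$
by (2). The local limit theorem for the negative binomial law gives probability at least $cL^{-3/4}$ to the value required in (7). ∎

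We now split the chain. At a visit to $\mathcal G$, begin a *trial*: take the pointer as origin and choose $(j,h)$ uniformly in $\mathcal R$. End the trial at $T_{j,h}$, or earlier if $C_1\ell$ steps have elapsed or a centred height has exceeded $11K\sqrt N$. For large $C_1$, these two cut-offs do not affect (7).

Using (7) and extra randomness, declare the trial successful with a probability $\epsilon_0\ge c$ that does not depend on its initial state. Do this so that, given success, $(j,h)$, $\zeta$ and $g'$ are uniform on their ranges, mutually independent, and independent of the history before the trial. A new trial starts as soon as the previous one has ended and the chain is in $\mathcal G$.

Let $\tau$ be the end of the first successful trial. It is a stopping time for an enlarged filtration in which the chain is still Markov. Let $\nu$ be the uniform law on $\mathcal G$, and put
$$\tilde\tau=\tau-\bar A(g_\tau)+\bar A(g_0).$$

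**Lemma 5.4.** *Start with $I_0=X_0=0$ and any law for $g_0$. Then $g_\tau$ has law $\nu$ and is independent of $(I_\tau,X_\tau,\tilde\tau)$. This triple is the sum of $(j,\,j+h,\,B(j,h)+\zeta)$ and an independent vector. Moreover $\tau\ge c\ell$ and $\mathbb E\exp(c\tau/\ell)<\infty$. If $g_0\in\mathcal G$, then*
$$\mathbb E\exp(c\tau/\ell)\le C,\quad \Big\|\max_{t\le\tau}|X_t|\Big\|_4\le CL,\quad \Big\|\max_{t\le\tau}|H_t-H_0-(1-\alpha)t|\Big\|_4\le CL^{3/4}.\tag{8}$$

*Proof.* If the successful trial starts at time $t_*$, then
$$\tilde\tau=[t_*-\bar A(g_{t_*})+\bar A(g_0)]+[B(j,h)+\zeta].$$
This gives the independence statements. The successful trial contains at least $c\ell$ moves.

Every trial ends with $D\le C\ell$. By (6), its duration plus the following wait has a uniformly bounded conditional exponential moment on the scale $\ell$. Since $\epsilon_0\ge c$, the same holds for $\tau$ when $g_0\in\mathcal G$. For other starting states we add the first wait, using (6).

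The second bound in (8) follows from the first, (5), Lemma 5.1 and the Cauchy–Schwarz inequality. The third follows from (3) and Burkholder's inequality. ∎

### 5.2. Proof of the mixing theorem

We first couple two chains up to a shift of time.

**Lemma 5.5.** *Let $u\ge1$ and $n\le L^{2/5}$ depend on $L$, with $n/u^2\to\infty$. Consider two labelled chains with possibly random initial states such that*
$$I_0-I_0'=O_P(L),\qquad H_0-H_0'=O_P(L),\qquad \sigma,\sigma'=O_P(u\ell).$$
*Given the initial states, they can be coupled so that, with probability tending to one, they occupy the same labelled state at stopping times $T,T'=O_P(n\ell)$ satisfying*
$$(1-\alpha)(T-T')=H'_0-H_0+o_P(L).\tag{9}$$

*Proof.* The first successes occur at times $O_P(u\ell)$. Let $(d_1,d_2)$ be the difference between the two values of $(I,y_I)$ at these times. Lemma 5.1 gives $d_1=O_P(uL)$. The identity $Nz_I=H-I-A(g)$ gives $d_2-md_1=O_P(u\sqrt L)$. Thus $(d_1,d_2)$ is a sum of $O_P(u)$ integer vectors, each of which shifts the uniform law on $\mathcal R$ by at most $1/2$ in total variation.

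We use the standard consequence of Mineka's coupling (Lindvall, 1992): if a shift moves a law by at most $1/2$, then it moves its $n$-fold convolution by at most $C/\sqrt n$.

Let $T,T'$ be the times of the $(n+1)$th successes. By Lemma 5.4, the increment of $(I,y_I)$ over the intervening cycles contains, as an independent summand, a sum of $n$ uniform points of $\mathcal R$. The final gaps are independent of this increment and have law $\nu$. Given the histories up to the first successes, the two final laws are therefore at distance $O_P(u/\sqrt n)=o_P(1)$. Couple them maximally, and sample each path given its endpoint.

When the endpoints agree, $H_T=H'_{T'}$. By (3) and Doob's inequality, (9) holds with error $O_P(\sqrt{n\ell})=o_P(L)$. ∎

*Proof of Theorem 3.1.* By taking subsequences we may assume that $N/L\to\rho$. By (3), (5) and Lemma 5.1,
$$V_t=(1-\alpha)t+o_P(L^2)\qquad\text{for }t=O(L^2).\tag{10}$$

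*Part 1.* Start with all particles adjacent. The maximum of $z$ never decreases, so $D(g_t)\ge(N-1)M/2-V_t$. For $t=\lfloor sL^2\rfloor$ with $s<\rho/2$, this is of order $L^2$ by (10). Under $\pi$ we have $D=O_P(\ell)$. Hence $d(sL^2)\to1$.

*The upper bound.* Let $s>\rho/2$ and $0<\eta<s-\rho/2$, and put $t_1=\lfloor(s-\eta)L^2\rfloor$. By (6), for any initial state, the probability of avoiding $\mathcal G$ throughout $(t_1,t_1+L^{8/5}]$ is at most
$$\mathbb P(\sigma>t_1)+t_1\max_{g\in\mathcal G}\mathbb P_g(\sigma>L^{8/5})=o(1).$$

Compare the chain with a stationary one, and relabel their states at time $t_1$. Suppose that we can arrange
$$I-I'=O(L),\qquad |H-H'|\le\delta L.\tag{11}$$
Apply Lemma 5.5 with $u=L^{1/10}$ and $n=\lfloor L^{3/10}\rfloor$. Within $o_P(L^2)$ further steps the chains reach the same state, with a time shift of at most $C\delta L+o_P(L)$.

From then on use common marks. Put $r=\lfloor\alpha(1-\alpha)\eta L^2/4\rfloor$. The total waiting time for the next $r$ right steps is negative binomial. Shifting this law by $k$ changes it by at most $C|k|/\sqrt r$ in total variation. We can therefore cancel the time shift, except with probability $C\delta/\sqrt\eta+o(1)$.

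By (10) and Lemma 5.1, the number of right steps in time $t=O(L^2)$ is $\alpha(1-\alpha)t+o_P(L^2)$. So these $r$ right steps end before time $sL^2$ with probability tending to one. We conclude that
$$\limsup d(sL^2)\le C\delta/\sqrt\eta+\limsup\mathbb P\big(\text{(11) cannot be arranged}\big).\tag{12}$$

To arrange (11), begin with $I=I'=0$ and $0\le X,X'<L$, so that $H-H'=O(L^2)$. By (4), a change of $I$ by $O(L)$ always achieves $\delta=1$. We use this labelling whenever no better one is available. Taking $\eta$ large in (12) gives $t_{\rm mix}\le CL^2$.

*Part 2.* Replacing $X$ by $X+nL$ changes $H/(L-1)$ by $nN/(L-1)$ modulo 1. If $\rho$ is irrational, boundedly many values of $n$ give a $\delta$-dense subset of the circle for large $L$. Hence (11) can be arranged for every fixed $\delta>0$, and (12) gives $d(sL^2)\to0$.

*Part 3.* If $N/L=p/q$, then (4) shows that
$$\Theta=\frac{qH}{L-1}-\frac{pX}{L(L-1)}\pmod 1$$
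does not depend on the labelling. For $t=\lfloor sL^2\rfloor$, we have $X_t-X_0=O_P(L^{3/2})$. So (3) gives, uniformly in the initial state,
$$\Theta_t-\Theta_0-\frac{q(1-\alpha)t}{L-1}\ \Longrightarrow\ \mathcal N\big(0,p(q-p)s\big)\pmod 1.$$

Applied to the stationary chain, this forces each nonconstant Fourier coefficient of the law of $\Theta$ to tend to zero. Thus $\Theta$ is asymptotically uniform under $\pi$. Lower semicontinuity of total variation now gives $\liminf d(sL^2)\ge\Phi(p(q-p)s)$.

Conversely, we can couple the states at time $t_1$ so that $\|\Theta-\Theta'\|\le\delta/2$, except with probability $\Phi(p(q-p)(s-\eta))+o(1)$. For labellings with $0\le X,X'<L$, the number $(H-H')/(L-1)$ is then within $\delta/2+o(1)$ of a multiple of $1/q$. A relabelling (4) with $0\le n<q$ achieves (11). Let $\delta\to0$ and then $\eta\to0$ in (12). This proves part 3.

Finally, $p(q-p)\rho/2\ge1/4$, and for $v\ge1/4$ we have
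$$\Phi(v)\le\sum_{n\geq1}\exp(-\pi^2n^2/2)<0.01.$$
Hence $t_{\rm mix}\sim\rho L^2/2\sim NL/2$ in parts 2 and 3. ∎

### 5.3. Proof of the spectral gap theorem

For real $\theta$, let $\mathcal V_\theta$ be the space of functions of the form $e(\theta X)\phi(g)$. It is finite-dimensional and invariant under the labelled chain. The spectrum of $P$ is the union of the spectra on the spaces $\mathcal V_\theta$ with $L\theta\in\mathbb Z$. For $|\log|\lambda||\le c/\ell$, define
$$F_\theta(\lambda)=\mathbb E_\nu\big[\lambda^{-\tilde\tau}e(\theta X_\tau)\big],$$
where the chain starts with $I_0=X_0=0$ and $g_0\sim\nu$.

**Step 1: the characteristic equation.** Suppose that $e(\theta X)\phi(g)$ is an eigenfunction whose eigenvalue $\lambda$ lies in this annulus. Optional stopping and Lemma 5.4 give, for every $g$,
$$\lambda^{-\bar A(g)}\phi(g)=\mathbb E_g\big[\lambda^{-\tilde\tau}e(\theta X_\tau)\big]\ \nu(\lambda^{-\bar A}\phi).$$
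Since $\phi\ne0$, the last factor is nonzero. Integrating against $\nu$ yields
$$F_\theta(\lambda)=1.\tag{13}$$

**Step 2: a local expansion.** For $k\in\mathbb Z$ put
$$\theta_k=\frac{kN}{L-1},\qquad\omega_k=\frac{k(1-\alpha)}{L-1},\qquad\lambda(w)=e(\omega_k)\exp(-w/\ell).$$
Suppose that $|k|L^{-1/4}+L|\theta-\theta_k|\le\delta\le 1$. By (2), the function
$$f=e\Big(\frac{kH}{L-1}+(\theta-\theta_k)X\Big)$$
belongs to $\mathcal V_\theta$. Write $f_t$ for its value at time $t$. Since $H_0=A(g_0)$, we have $\lambda(0)^{-t-\bar A(g_0)}f_t=e(\Psi_t)$, where
$$\Psi_t=\frac k{L-1}\big(H_t-H_0-(1-\alpha)t\big)+(\theta-\theta_k)X_t+O(|k|/L).$$
Likewise $\lambda(0)^{-\tilde\tau}e(\theta X_\tau)=e(\Psi)$ with $\Psi=\Psi_\tau+O(|k|/L)$. By (8), $\|\max_{t\le\tau}|\Psi_t|\|_4\le C\delta$.

Put $\mu=\mathbb E_\nu\tilde\tau/\ell=\mathbb E_\nu\tau/\ell\asymp1$. Taylor's formula and (8) give, for $|w|\le c$,
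$$F_\theta(\lambda(w))=1+\mu w+2\pi\mathrm i\,\mathbb E_\nu\Psi+O(|w|^2+\delta^2),\tag{14}$$
$$\frac{d}{dw}F_\theta(\lambda(w))=\mu+O(|w|+\delta).\tag{15}$$

**Step 3: existence of a slow eigenvalue.** In the setting of Step 2, let $k\ge1$ and $\delta=o(1)$. The number $w_0=-2\pi\mathrm i\,\mathbb E_\nu\Psi/\mu$ is purely imaginary and of size $O(\delta)$. Apply Rouché's theorem to (14) on the circle $|w-w_0|=R\delta^2$, with $R$ a large constant. It gives a solution $\lambda=\lambda(w)$ of (13) with
$$|w|\le C\delta,\qquad|\operatorname{Re}w|\le C\delta^2.$$

To see that $\lambda$ is an eigenvalue, define a linear functional on $\mathcal V_\theta$ by
$$\mathcal J(\psi)=\mathbb E_\nu\sum_{t<\tau}\lambda^{-t-\bar A(g_0)}\psi(g_t,X_t).$$
For $\psi=e(\theta X)\phi(g)$, the Markov property and telescoping give
$$\mathcal J(\lambda^{-1}P\psi-\psi)=\big(F_\theta(\lambda)-1\big)\,\nu(\lambda^{-\bar A}\phi)=0.$$
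On the other hand, Step 2 gives $\mathcal J(f)=\mathbb E_\nu\tau+O(\delta\ell)\ne0$. So $P-\lambda$ is not onto $\mathcal V_\theta$, and $\lambda$ is an eigenvalue. It differs from 1, since $c/L\le\omega_k=o(1)$ and $|w|/\ell=o(1/L)$.

Now choose $k$ attaining $\gamma_*$, and let $\theta$ be a point of $L^{-1}\mathbb Z$ nearest to $\theta_k$. Then
$$L|\theta-\theta_k|=\Big\|\frac{kN}{L-1}\Big\|=\Big\|\frac{kN}L\Big\|+O(k/L).$$
We may thus take $\delta^2=C\ell\gamma_*=O(L^{-1/4})$. This proves $\operatorname{gap}\le C\gamma_*$.

**Step 4: location of all slow eigenvalues.** Let $\lambda=\exp(-\gamma)e(\omega)$ be an eigenvalue on $\mathcal V_\theta$, with $L\theta\in\mathbb Z$ and $|\omega|\le1/2$. Put $\delta=\sqrt{\gamma\ell}$. We may assume that $\delta$ is below a small constant, since otherwise $\gamma\ge c/\ell\ge c\gamma_*$.

By Lemma 5.4, $F_\theta(\lambda)$ is a product of two factors. One has modulus at most $1+C\delta^2$. The other is within $C\delta^2$ of $\mathbb E\,e(\Xi)$, where
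$$\Xi=\theta(j+h)-\omega\big(B(j,h)+\zeta\big).$$
Therefore (13) implies
$$\min_{|b|=1}\|e(\Xi)-b\|_2=\big(2-2|\mathbb E\,e(\Xi)|\big)^{1/2}\le C\delta.\tag{16}$$
This bound remains true, with another constant, if $\Xi$ is changed by $O(\delta)$. If $J$ is uniform on $r\ge2$ consecutive integers, then
$$|\mathbb E\,e(xJ)|\le1-c\min(1,r^2\|x\|^2).$$
We apply this inequality to $\zeta$, $h$ and $j$ in turn.

First, averaging over $\zeta$ gives $|\omega|\le C\delta L^{-3/4}$. So we may drop $\zeta$ and the rounding in $B$. With $\omega'=\omega/(1-\alpha)$, the phase becomes
$$(\theta-N\omega')h+\big(\theta+(M-1)\omega'\big)j.$$

Second, average over $h$ given $j$. After changing $\theta$ by an integer, the number $u=\theta-N\omega'$ satisfies $|u|\le C\delta L^{-1/2}$. So we may replace $uh$ by $umj$, and the phase becomes $\big((L-1)\omega'+uL/N\big)j$.

Third, averaging over $j$ gives an integer $k$ such that
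$$(L-1)\omega'+uL/N=k+v,\qquad|v|\le C\delta/L.$$

Solving these relations, we find $L\theta=\big(LN(k+v)-Lu\big)/(L-1)$. Consequently
$$|k|\le C\delta L^{1/4},\qquad L|\theta-\theta_k|\le C\delta,\qquad|\omega-\omega_k|\le C\delta/\ell.\tag{17}$$

Suppose that $k=0$. Then $\theta=0$, because $L\theta$ is an integer, and $\lambda=\lambda(w)$ with $|w|\le C\delta$. By (15), the map $w\mapsto F_0(\lambda(w))$ is injective on a fixed disc around 0. Since $F_0(1)=1$, equation (13) forces $\lambda=1$.

Suppose that $k\ne0$. Then (17) gives $k^2L^{-1/2}+\|kN/L\|^2\le C\delta^2$, that is, $\gamma\ge c\gamma_*$. Hence $\operatorname{gap}\asymp\gamma_*$.

**Step 5: the constant at rational density.** Let $N/L=p/q$. Consider an eigenvalue $\lambda\ne1$ with $1-|\lambda|=O(L^{-2})$. In (17) we then have $\delta=O(L^{-1/4})$. It follows that $k$ is a bounded nonzero multiple of $q$, that $L|\theta-\theta_k|=O(1/L)$, and that $\lambda=\lambda(w)$ with $w=o(1)$.

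The exact eigenvalue $\lambda_k$ on $\mathcal V_{\theta_k}$, from Section 3.1, equals $\lambda(w')$ with $w'=O(L^{-1/2})$. Step 1 gives $F_{\theta_k}(\lambda_k)=1$, so (8) gives $F_\theta(\lambda_k)=1+O(1/L)$. By (15), $w-w'=O(1/L)$. Therefore
$$1-|\lambda|=1-|\lambda_k|+O(L^{-5/2})\sim2\pi^2\alpha(1-\alpha)k^2L^{-2}.$$
The smallest possible value of $|k|$ is $q$, and Step 3 provides an eigenvalue with $k=q$. This completes the proof of Theorem 3.2. ∎

### 5.4. Proof of the decorrelation theorem

Under $\pi$, the occupied sites are a sample without replacement. Hoeffding's inequality shows that every moment of $S$ is bounded uniformly in $L$. By the finite-population central limit theorem, $S$ converges in law to an exponential variable of mean $1-\rho$ whenever $N/L\to\rho$. Its variance is therefore bounded away from zero.

One step changes $\sqrt S$ by at most $2\pi/(L\sqrt N)\le C/\ell$. This proves the claim for $t=o(\ell)$.

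Suppose now that $t/\ell\to\infty$. Take two independent initial states of law $\pi$, labelled so that (11) holds with $\delta=1$. By (6), we have $\sigma,\sigma'=O_P(\ell)$. Apply Lemma 5.5 with $u=1$ and with $n\to\infty$ slowly enough that $n\ell=o(t)$. After they meet, let the two chains use the same coins.

With probability tending to one, they then follow the same path up to a time shift $O_P(L)=o_P(\ell)$. Thus $S_t-S'_t\to0$ in probability, and also in $L^2$ by the moment bounds. Given the initial states, the second chain has its usual law, so $S_t'$ is independent of $S_0$. Hence $\operatorname{Cov}(S_0,S_t)\to0$, which proves Theorem 3.3. ∎
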